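# Nearly Optimal Auctions with Correlated Bidders are Almost Easy

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study revenue maximization for a single item when the bidders' values are correlated and the distribution is accessed through an oracle. Dobzinski, Fu and Kleinberg [STOC'11] gave a polynomial time truthful-in-expectation $(\frac32+\epsilon)$-approximation. Chen, Hu, Lu and Wang [WINE'11] improved the ratio to $1+\frac1e+\epsilon$.

We determine the complexity of every better constant ratio. Let $N$ be the combined support size of the marginals. For every fixed $\epsilon>0$ we give a truthful-in-expectation $(1+\epsilon)$-approximation that runs in time $N^{O(\log N/\log\log N)}$. Conversely, every constant ratio below $1+\frac1e$ requires $N^{\Omega(\log N/\log\log N)}$ queries. Hence $1+\frac1e$ is the exact threshold for polynomial time, and the running time of our mechanism is optimal up to the constant in the exponent.

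Our construction also shows that randomized auctions can outperform deterministic ones by a factor arbitrarily close to $1+\frac1e$.

# 1 Introduction

A seller offers one item to $n$ bidders and wants to maximize her expected revenue. For independent values, Myerson [14] found the best auction. For correlated values, Ronen [17] proposed to look for approximations. His *lookahead auction* deals only with the highest bidder, at a price computed from the other bids, and earns half of the optimum.

Dobzinski, Fu and Kleinberg [7] showed that an optimal truthful-in-expectation auction solves a linear program whose size is polynomial in the support of the distribution. That support is typically exponential in $n$, so they solve the program only for the $k$ highest bidders, conditioned on the remaining bids. This *$k$-lookahead auction* is a $\frac{3k-1}{2k-1}$-approximation, and for fixed $k$ it runs in polynomial time in the oracle model of Ronen and Saberi [18]. We take up two directions that their paper leaves open.

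**Research Direction I: Going Beyond Lookahead**

Chen, Hu, Lu and Wang [6] sharpened the ratio of the $k$-lookahead auction to $1+e^{-(1-1/k)}$, which tends to $1+\frac1e\approx1.368$. Dobzinski and Uziely [8] proved that this limit is tight for that auction. Their example is easy for other mechanisms, so the question of [7] remained: what ratio is achievable in polynomial time? And how much time is needed to come close to the optimum?

**Research Direction II: The Value of Randomization**

For two bidders, deterministic auctions are as good as randomized ones [7], and the best one can be found efficiently [15, 7]. Applying this to the 2-lookahead auction bounds the gap for any number of bidders by $1+1/\sqrt e\approx1.607$ [6, 7]. The gap was shown to be at least $1.001$ in [7], and at least $14/13\approx 1.077$ by Caragiannis, Kaklamanis and Kyropoulou [5].

**Our Results**

Our main result answers both questions of the first direction.

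**Theorem 1.1** *Fix $1<\alpha<1+\frac1e$. In the oracle model, both the time and the number of queries needed for a truthful-in-expectation, individually rational $\alpha$-approximation are $N^{\Theta(\log N/\log\log N)}$.*

Thus no polynomial time mechanism improves on the constant of [6, 7], while slightly superpolynomial time recovers essentially all of the revenue. The lower bound is unconditional.

Section 3 proves the upper bound. The optimal auction is an exponentially large packing program, and a mechanism needs only the few variables that concern the submitted bids. We give a process that solves the program in $O(\log^2N/\log\log N)$ steps. Its state can be sampled exactly from a *constant* expected number of samples of the previous state.

Section 4 proves the lower bound. In our instances, beating $1+\frac1e$ requires selling to a low bidder when the high bidder declines. Doing so amounts to finding a fractional packing of lines in a grid. We hide a good packing under $\Theta(\log N/\log\log N)$ random masks, each of which multiplies the number of queries by $N^{\Omega(1)}$.

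In Section 5 we use the same reduction for the second direction: *the gap between truthful-in-expectation and deterministic auctions is at least $1+\frac1e$.*

**Open Questions**

We do not know whether the ratio $1+\frac1e$ itself, with no $\epsilon$, is achievable in polynomial time. Our lower bound compares with the optimal truthful-in-expectation auction, and we have no analogue for the deterministic benchmark. It allows all marginal and conditional queries on exact values, which covers the oracle of [7], but not queries about intervals of values. Finally, where in $[1+\frac1e,\,1+\frac1{\sqrt e}]$ does the gap of Section 5 lie?

**Relation to earlier work**

The packing formulation is from [7, Appendix D.2]. Our process builds on multiplicative methods for positive linear programs [12, 2, 1]. Distributed algorithms for such programs [11] can be simulated by queries [16], but simulating their $O(\log^2N)$ rounds directly costs $N^{O(\log^2N)}$. Sampling has been used to speed up such simulations for set cover [13], and exact sampling by Bernoulli factories was brought to mechanism design in [9]. Our saving of $\log\log N$ is similar in spirit to that of [3] for vertex cover.

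In the lower bound, the distribution of the high bidder is essentially that of Dobzinski and Uziely [8]. They also encode his optimal price in a checksum of the low bids. We replace the checksum by a variant of Shamir's secret sharing [19], so that a hidden set of low bidders can decode the price. Layered hard instances appear in lower bounds for local matching algorithms [11, 4].

# 2 Preliminaries

**The Single-Item Setting**

Values are drawn from a distribution $\mathcal D$. Let $V_i\subset\mathbb R_{\ge0}$ be the finite support of the $i$-th marginal, and let $V=\prod_iV_i$ and $N=\sum_i|V_i|$. On bids $v$, a mechanism gives the item to bidder $i$ with probability $x_i(v)$, where $\sum_ix_i(v)\le1$, and charges him $p_i(v)$ in expectation.

The mechanism is *truthful in expectation* if bidding $v_i$ maximizes $v_ix_i-p_i$ for every $v_{-i}$. It is *individually rational* (IR) if $p_i(v)\le v_ix_i(v)$, and *ex-post IR* if only the winner pays and he never pays more than his bid. As in [7], these conditions apply to all bids, including those outside the support of $\mathcal D$. We write $OPT$ for the best revenue of a truthful-in-expectation IR mechanism. An *$\alpha$-approximation* earns at least $OPT/\alpha$.

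In the *oracle model*, a mechanism is a randomized algorithm that receives the bids and the sets $V_i$. It may query $\Pr[v_i=a_i\text{ for all }i\in S]$ for any set $S$ and values $a_i$. Conditional probabilities are ratios of such answers. Our mechanism only queries complete profiles. Bounds on time and queries are worst-case, and time counts arithmetic operations and coin tosses.

**Rays**

For a bidder $i$, a profile $v_{-i}$ and a price $p\in V_i$, define the *ray*
$$R=\{(u,v_{-i}):u\in V_i,\ u\ge p\}.$$
We regard $R$ as labeled by $(i,v_{-i},p)$, and give it weight $w_R=p\Pr[R]$. A ray has at most $N$ points, and a point lies on at most $N$ rays. A *ray packing* is a vector $y\ge0$ with $\sum_{R\ni v}y_R\le1$ for all $v\in V$.

**Lemma 2.1 ([7])** *$OPT$ is the maximum of $\sum_Rw_Ry_R$ over ray packings. Every ray packing is implemented by a truthful-in-expectation, ex-post IR mechanism with revenue $\sum_Rw_Ry_R$.*

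**Proof:** Take a truthful IR mechanism, fix $v_{-i}$, and let $u_1<u_2<\cdots$ list $V_i$. By truthfulness $x_i$ is nondecreasing in $v_i$. Let $y_j$ be its increment at $u_j$, with $y_1=x_i(u_1)$. IR and truthfulness give $p_i(u_j)\le\sum_{l\le j}u_ly_l$ by induction. So the increments form a ray packing whose weight bounds the revenue.

Conversely, let $y$ be a ray packing. Round each bid down into $V_i$, or up to $\min V_i$ if it is smaller, obtaining $v$. Select at most one ray through $v$, each $R$ with probability $y_R$. If the ray $(i,v_{-i},p)$ is selected and $i$ bid at least $p$, sell to him at price $p$. Bidder $i$ then buys at each price $p$ not exceeding his bid with a probability that he cannot influence, so truthful bidding is optimal. □

The packing $y\equiv1/N$ shows that
$$\sum_Rw_R\le N\cdot OPT.\tag{1}$$

# 3 A Nearly Optimal Truthful-in-Expectation Mechanism

**Theorem 3.1** *For every fixed $\epsilon>0$ there is a truthful-in-expectation, ex-post IR $(1+\epsilon)$-approximation that runs in time $N^{O(\log N/\log\log N)}$ in the oracle model.*

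We prove that the revenue is at least $(1-16\epsilon)OPT$ for $\epsilon\le1/20$, which suffices. We use $N$ only as an upper bound, so we may assume that it is large in terms of $\epsilon$. Discard rays of weight zero and points on no remaining ray. Set
$$B=\lceil9\epsilon^{-2}\ln N\rceil,\qquad K=\lceil B/\ln\ln N\rceil,\qquad\eta=\frac1{2K},\qquad T=2KB.$$

## 3.1 The Process

The following deterministic process is defined on all rays and points. The mechanism will only sample from it.

- Initially $y_R=1/N$ and $c_v=W_v/N^2$, where $W_v=\sum_{R\ni v}w_R$.
- At each time $t=0,1,\dots,T-1$, define
$$\ell_v=\sum_{R\ni v}y_R,\qquad\lambda_v=\Big(\frac{1+\ell_v}{2+\epsilon}\Big)^K,\qquad z_v=c_v\lambda_v,$$
$$z(R)=\sum_{v\in R}z_v,\qquad s_R=\frac{w_R-z(R)}{w_R+z(R)}.$$
- Then update simultaneously
$$y_R\leftarrow y_R(1+\eta s_R),\qquad c_v\leftarrow c_v\Big(1+\epsilon^2\frac{\lambda_v}{1+\lambda_v}\Big).$$

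We call $\ell_v$ the *load* of $v$, and $z_v$ acts as its dual price. Loads may exceed 1 considerably, but $c_v$ remembers past overloads and makes them rare. Superscripts denote time, and bars denote averages over $0\le t<T$.

**Lemma 3.2** *For all $v$ and $t\le T$ we have $\ell_v^t\le2\sqrt{\ln N}$. Moreover, $\bar\ell_v\le1+3\epsilon$ for all $v$, and $\sum_Rw_R\bar y_R\ge(1-10\epsilon)OPT$.*

The proof is in Appendix A.

## 3.2 Sampling the Process

At each time we consider three families of distributions, specified by unnormalized weights.

1. $\mu_v$ gives weight $y_R$ to each ray $R\ni v$, and weight 1 to a symbol $\bot$.
2. $\mu_R$ gives weight $z_v$ to each point $v\in R$, and weight $w_R$ to $\bot$.
3. $\nu_v$ gives weight $\lambda_v$ to a symbol $\top$, and weight 1 to $\bot$.

**Lemma 3.3** *Each of these distributions at time $t\le T$ can be sampled exactly in expected time $2^{O(t)}\mathrm{poly}(N)$.*

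**Proof:** At time 0, the weights of any one distribution can be computed with $\mathrm{poly}(N)$ queries. We show that a sample at time $t+1$ needs an expected $O(1)$ samples at time $t$.

For a quantity $a$, write $r(a)=a^{t+1}/a^t$. We first construct coins of bias $r(a)/2$ for $a=y_R,c_v,\lambda_v$.

- A sample from $\mu_R$ is $\bot$ with probability $(1+s_R)/2$. Use this coin with probability $\eta$, and a fair coin otherwise. The resulting bias is $r(y_R)/2$.
- Output heads with probability $1/2$. With a further probability $\epsilon^2/2$, output heads if a sample from $\nu_v$ is $\top$. The bias is $r(c_v)/2$.
- We have $r(\lambda_v)=(1+\eta\zeta)^K$, where $\zeta=\sum_{R\ni v}y_Rs_R/(1+\ell_v)$. To toss a coin of bias $(1+\zeta)/2$, sample $\mu_v$. On outcome $R$ toss the coin of bias $(1+s_R)/2$, and on $\bot$ toss a fair coin.

  Now run $K$ independent trials. Each passes outright with probability $\frac{1-\eta}{1+\eta}$, and otherwise passes if the $\zeta$-coin shows heads. A trial thus passes with probability $\frac{1+\eta\zeta}{1+\eta}$, and the expected total number of $\zeta$-coins is at most $2\eta K=1$. Output heads if all trials pass and a coin of known bias $(1+\eta)^K/2<1$ shows heads. The bias is $r(\lambda_v)/2$.

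Since $r(z_v)=r(c_v)r(\lambda_v)$, we get a coin of bias $r(a)/4$ for every weight $a$ of the three distributions. This includes the constant weight of $\bot$. All these ratios are at least $(1-\eta)^K\ge1/2$.

To sample at time $t+1$, sample at time $t$ and accept an outcome of weight $a$ with probability $r(a)/4$. Repeat until acceptance. The accepted outcome has the correct distribution, and the expected number of attempts is at most 8. Every recursive call uses fresh randomness, so the expected costs satisfy $C_{t+1}\le O(1)\cdot C_t+\mathrm{poly}(N)$. □

## 3.3 The Mechanism

Give every ray its own independent random string, and use it to define an estimate $\hat y_R\ge0$ as follows. Let $v$ be the lowest point of $R$. Then $y_R^t=\mu_v^t(R)/\mu_v^t(\bot)$, and $\mu_v^t(\bot)\ge1/N$ by Lemma 3.2. By Hoeffding's inequality, $\mathrm{poly}(N)$ samples for each $t$ estimate $\bar y_R$ within $\epsilon/N$, except with probability $\epsilon/(2N^2)$.

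If this computation exceeds $2N^2/\epsilon$ times the bound on its expected time, stop it and set $\hat y_R=0$. By Markov's inequality,
$$\Pr\big[|\hat y_R-\bar y_R|>\epsilon/N\big]\le\epsilon/N^2.$$
The mechanism implements, as in Lemma 2.1, the vector
$$y'_R=\hat y_R\Big/\max\Big\{1,\ \max_{v\in R}\sum_{R'\ni v}\hat y_{R'}\Big\}.$$

**Proof:** (of Theorem 3.1) For every choice of the strings, $y'$ is a ray packing that does not depend on the bids. Hence the mechanism is truthful in expectation and ex-post IR.

On given bids it needs $y'_R$ for at most $N$ rays, and therefore $\hat y_R$ for at most $N^3$ rays. It generates their strings on demand and computes each estimate once. The running time is $2^{O(T)}\mathrm{poly}(N)$, and $T=O(\epsilon^{-4}\log^2N/\log\log N)$.

At most $N^2$ rays meet a given ray $R$, counting $R$ itself. With probability at least $1-\epsilon$ all their estimates are accurate, and then $y'_R\ge(\bar y_R-\epsilon/N)/(1+4\epsilon)$. By (1) and Lemma 3.2, the revenue is at least
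$$\frac{(1-\epsilon)(1-11\epsilon)}{1+4\epsilon}\,OPT\ge(1-16\epsilon)OPT.\qquad\square$$

# 4 A Matching Lower Bound

**Theorem 4.1** *There is an absolute constant $c>0$ such that for every fixed $\alpha<1+\frac1e$, no truthful-in-expectation IR mechanism is an $\alpha$-approximation on all distributions while making at most $N^{c\log N/\log\log N}$ queries for all large $N$.*

Theorems 3.1 and 4.1 together give Theorem 1.1. Combining Theorem 4.1 with [6, 7], we also get:

**Corollary 4.2** *The infimum of the ratios achievable in polynomial time in the oracle model is $1+\frac1e$. The $k$-lookahead auctions approach it.*

## 4.1 Hidden Packings

Let $d$ be a large integer; $o(1)$ refers to $d\to\infty$. Set
$$m=d^2,\qquad n=d^{10},\qquad k=\Big\lfloor\frac{\ln d}{2\ln\ln d}\Big\rfloor.$$
For a point $a\in\mathbb Z_m^n$, the *line* $L_i(a)$ consists of the $m$ points that agree with $a$ outside coordinate $i$. Let $C=\{a:\sum_ia_i=0\}$ be the set of *centers*. Every line contains exactly one center.

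A *line packing* is a function $f\ge0$ on lines with $\sum_{L\ni a}f(L)\le1$ for every $a\in\mathbb Z_m^n$. Given a function $X$ from lines to $\{0,1\}$, define
$$\mathrm{val}_X(f)=\frac1{|C|}\sum_LX(L)f(L)=\mathop{\mathbb E}_{a\in C}\sum_iX(L_i(a))\,f(L_i(a))\le1.$$

**Proposition 4.3** *There is a distribution over functions $X$ with the following properties.*

1. *$\mathbb E_X\max_f\mathrm{val}_X(f)=1-o(1)$.*
2. *Suppose that a randomized algorithm, given a line $L$, makes at most $d^{k/2}$ queries to $X$ and accepts with probability $f_X(L)$. If $f_X$ is a line packing for every $X$, then $\mathbb E_X\mathrm{val}_X(f_X)=o(1)$, uniformly over such algorithms.*

The proof is in Appendix B.

## 4.2 Description of the Distribution

Fix $\epsilon>0$. To every $X$ we associate a distribution $\mathcal D_X$ with a *high* bidder 0 and *low* bidders $1,\dots,n$.

**The high bidder.** For $A>1$, let $U$ and $h$ be independent, with
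$$\Pr[U\ge t]=\frac At,\qquad\Pr[h\ge t]=\frac{(A-1)t}{A(t-1)}\qquad(t\ge A).$$
The variable $h$ has an atom at infinity. We have
$$\Pr[U<h]=\int_A^\infty\frac{A-1}{t(t-1)}\,dt=(A-1)\ln\frac A{A-1},$$
which equals $A/e$ at $A=e/(e-1)$.

Choose a rational $A$ near this value, and round $U$ and $h$ down to a sufficiently long and fine rational grid $A=t_1<\dots<t_r$. These choices depend only on $\epsilon$. Let $v_0=\min(U,h)$. Then:

- **(P1)** Given $h$, every price $t_j\le h$ earns exactly $A$ from bidder 0.
- **(P2)** $t_j\Pr[v_0=h=t_j]\ge\Pr[v_0=t_j]$ for all $j$.
- **(P3)** $\Pr[v_0<h]\ge A/e-\epsilon$.

For $j<r$, both sides of (P2) equal $\frac{A-1}{t_j-1}-\frac{A-1}{t_{j+1}-1}$. For $j=r$, it holds because $v_0=t_r$ forces $h=t_r$.

**The low bidders.** Take a prime $n<q\le2n$. Split $\mathbb F_q$ into $r$ classes of size at least $q/(2r)$, one for each value of $h$. A low bidder has a *label*
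$$(g_i,a_i,b_i)\in[n^2]\times\mathbb Z_m\times\mathbb F_q^2.$$
We identify labels with distinct values in $[1,1+\epsilon]$, in lexicographic order with $g_i$ most significant. For a center $a$, define linear maps on $\mathbb F_q^2$ by
$$\Pi_i(b',b'')=\begin{cases}(b',b'')&\text{if }X(L_i(a))=0,\\(b',\,ib')&\text{if }X(L_i(a))=1.\end{cases}$$
The images of any two of these maps span $\mathbb F_q^2$. The distribution $\mathcal D_X$ is generated as follows.

1. Draw $(h,v_0)$, and draw $\sigma$ uniformly from the class of $h$.
2. Independently, draw $g\in[n^2]^n$ and $a\in C$ uniformly.
3. Draw $b$ uniformly subject to $\sum_i\Pi_ib_i=(0,\sigma)$.

Conditioned on $(h,v_0,\sigma,g,a)$, linear algebra gives three facts.

- **(S1)** For $i\ne j$, the vector $b_{-\{i,j\}}$ is uniform.
- **(S2)** If $X(L_i(a))=0$, then $b_{-i}$ is uniform.
- **(S3)** If $X(L_i(a))=1$, then $(a,b_{-i})$ determines $\sigma$, and $b_{-i}$ is uniform among the $q^{2n-3}$ vectors that give this $\sigma$.

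For (S3), the first coordinate of the equation determines $b_i'$, and hence $\Pi_ib_i$. By (S1), the sets $V_i$ do not depend on $X$. For large $d$ we have $N\le5d^{52}$.

## 4.3 Analysis of the Distribution

**Lemma 4.4** *A query to $\mathcal D_X$ can be answered with at most $n$ queries to $X$.*

**Proof:** If two low bidders are left unspecified, the answer does not depend on $X$, by (S1). Otherwise at most one center $a$ is consistent with the query, and it suffices to read $X$ on the $n$ lines through $a$. □

**Lemma 4.5** *For every line packing $f$, $OPT(\mathcal D_X)\ge A+(A/e-\epsilon)\,\mathrm{val}_X(f)$.*

**Proof:** We construct a ray packing. Suppose that the low bids satisfy $a\in C$ and $\sum_i\Pi_ib_i=(0,\sigma)$ for some $\sigma$. Let $h$ be the value whose class contains $\sigma$, and put $y_R=1$ on the ray of bidder 0 with price $h$.

For a low bidder $i$, the other bids determine the line $L=L_i(a)$ and its center. If $X(L)=1$, they determine a value $h_i$ through (S3), applied at that center. If in addition $v_0<h_i$, put $y_R=f(L)$ on his ray with price $\min V_i\ge1$.

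At a profile covered by a chosen ray of bidder 0, every defined $h_i$ equals $h\le v_0$, so no other chosen ray is present. At any other profile the load is at most $\sum_if(L_i(a))\le1$. Since $a$ is independent of $(h,v_0)$, the bound follows from (P1) and (P3). □

Now consider any truthful-in-expectation IR mechanism for $\mathcal D_X$. For $i\ge1$, let $\hat x_i(v)$ be the value of $x_i$ after replacing $i$'s label by the smallest label with the same $g_i$. Then $\hat x_i\le x_i$, and $\hat x_i$ does not depend on $(a_i,b_i)$. So for fixed $\omega=(v_0,g,b)$, the formula
$$f^\omega(L_i(a))=\hat x_i(v_0,g,a,b)$$
defines a line packing. Here we use feasibility at all $a\in\mathbb Z_m^n$, and not only at centers.

**Lemma 4.6** *The revenue of the mechanism is at most $A+\epsilon+\frac1n+2r\,\mathbb E_\omega\mathrm{val}_X(f^\omega)$. In this expectation $v_0$ has its marginal distribution, and $g,b$ are independent and uniform.*

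**Proof:** By monotonicity, $x_i$ is at most the value of $\hat x_i$ at $g_i+1$, taken to be 1 if $g_i=n^2$. Since $g_i$ is uniform and independent of everything else, telescoping gives $\mathbb E[x_i-\hat x_i]\le1/n^2$.

Write $\sum_{i\ge1}\hat x_i=u_0+u_1$, where $u_j$ collects the bidders with $X(L_i(a))=j$. By IR, the low bidders pay in expectation at most
$$\mathbb Eu_0+\mathbb Eu_1+\tfrac1n+\epsilon.$$

Conditioned on the low bids, $h$ is known and $v_0$ has its distribution given $h$. By (P1) and the payment bound in Lemma 2.1, bidder 0 then pays at most $A\,x_0(h,v_{-0})$ in expectation. As $x_0\le1-u_0$, his overall expected payment is at most
$$\mathbb E[x_0v_0\mathbf 1_{v_0=h}]\le A-\mathbb E[u_0v_0\mathbf 1_{v_0=h}].$$
By (S2), $\mathbb E[u_0\mid v_0,h]$ depends only on $v_0$. So (P2) gives $\mathbb E[u_0v_0\mathbf 1_{v_0=h}]\ge\mathbb Eu_0$, and the $u_0$ terms cancel.

It remains to bound $\mathbb Eu_1$. Given $(v_0,g,a)$, each value of $\sigma$ has probability at most $2r/q$. By (S3), if $X(L_i(a))=1$, then each value of $b_{-i}$ has at most $2r$ times its uniform probability. Hence $\mathbb Eu_1\le2r\,\mathbb E_\omega\mathrm{val}_X(f^\omega)$. □

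**Proof:** (of Theorem 4.1) Choose $c$ so that $nN^{c\log N/\log\log N}\le d^{k/2}$ for large $d$. This is possible because $N\le5d^{52}$. Draw $X$ as in Proposition 4.3.

For fixed $\omega$, consider the algorithm that runs the mechanism on the profile defining $\hat x_i$ and accepts if $i$ wins. It accepts with probability $f^\omega(L_i(a))$. By Lemma 4.4 it makes at most $d^{k/2}$ queries to $X$.

By Proposition 4.3 and Lemma 4.6, the revenue averaged over $X$ is at most $A+\epsilon+o(1)$. By Proposition 4.3 and Lemma 4.5, the average of $OPT$ is at least $A(1+\frac1e)-\epsilon-o(1)$. For small $\epsilon$ and large $d$, the ratio exceeds $\alpha$ for some $X$. □

# 5 Deterministic vs. Truthful-in-Expectation Mechanisms

The next result places no restriction on computation.

**Theorem 5.1** *For every $\alpha<1+\frac1e$ there is a distribution on which every deterministic truthful IR mechanism earns less than $OPT/\alpha$.*

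The same then holds for distributions over such mechanisms. We need a counting lemma, which we prove by the method of Kleitman and Winston [10].

**Lemma 5.2** *For large $d$, there are at most $2^{3|C|}$ families of pairwise disjoint lines.*

**Proof:** Write $\kappa=|C|$. There are $m\kappa$ points and $n\kappa$ lines. A set $S$ of at least $2\kappa$ lines covers the average point $|S|/\kappa\ge2$ times. By convexity it contains at least $m|S|^2/(2\kappa)$ ordered intersecting pairs. So some line of $S$ meets an $m/(2\kappa)$ fraction of $S$.

Given a disjoint family $F$, start with all lines. Repeatedly pick the line that meets the most remaining lines, breaking ties in a fixed order. If it is in $F$, record it and delete it together with all lines it meets. Otherwise delete just that line. Stop when fewer than $2\kappa$ lines remain.

At most $\phi=\lceil(2\kappa/m)\ln n\rceil$ lines are recorded. The recorded set determines the whole run, and $F$ consists of the recorded lines and a subset of the remaining ones. There are at most $(en\kappa/\phi)^\phi\le(enm)^\phi\le2^\kappa$ recorded sets, and at most $2^{2\kappa}$ subsets for each. □

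**Proof:** (of Theorem 5.1) Let $X(L)=1$ independently with probability $d/n$, and call these lines *chosen*. Put $f(L)=1/(d+d^{2/3})$ on each chosen line all of whose points lie on at most $d+d^{2/3}$ chosen lines. This is a line packing. By the Chernoff bound, a chosen line fails the condition with probability at most $me^{-\Omega(d^{1/3})}=o(1)$. So $\mathbb E\,\mathrm{val}_X(f)=1-o(1)$, and since the value is at most 1, it is $1-o(1)$ with probability $1-o(1)$.

By Lemma 5.2, the probability that there are $\epsilon|C|/r$ pairwise disjoint chosen lines is at most $2^{3|C|}(d/n)^{\epsilon|C|/r}=o(1)$. Fix an $X$ for which $f$ has value $1-o(1)$ and no such family exists.

For a deterministic mechanism, every $f^\omega$ is the indicator of a disjoint family. Lemma 4.6 therefore bounds its revenue by $A+3\epsilon+o(1)$. Lemma 4.5 gives $OPT\ge A(1+\frac1e)-\epsilon-o(1)$. Take $\epsilon$ small and $d$ large. □

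# A Appendix for Section 3

We prove Lemma 3.2 in three claims. Throughout, $N$ is large in terms of $\epsilon$.

**Claim A.1** *We have $\ell_v^t\le2\sqrt{\ln N}$ and $\bar\ell_v\le1+3\epsilon$.*

**Proof:** Call $v$ *overloaded* if $\ell_v\ge1+\epsilon$, and *saturated* if $c_v\ge3W_v$. When $v$ is overloaded, $\lambda_v\ge1$, so $c_v$ grows by a factor of at least $1+\epsilon^2/2$. Since $c_v$ never decreases and $(1+\epsilon^2/2)^B\ge3N^2$, the point is overloaded and unsaturated at most $B$ times. When it is overloaded and saturated, $s_R\le-1/2$ for every $R\ni v$, so its load is multiplied by at most $1-\eta/2$.

Consider the excess
$$\max\Big\{0,\ \ln\frac{\ell_v}{(1+\epsilon)(1+\eta)}\Big\}.$$
It starts at 0. It can increase only when $v$ is overloaded and unsaturated, and then by at most $\eta$. Its total increase is therefore at most $\eta B\le\frac12\ln\ln N$, which proves the first bound.

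If $v$ is saturated and $\ell_v>1+2\epsilon$, the excess drops by at least $\eta/2$. This happens at most $2B$ times. So $\ell_v>1+2\epsilon$ at most $3B$ times in all, and
$$\bar\ell_v\le1+2\epsilon+\frac{6B\sqrt{\ln N}}{T}\le1+3\epsilon.\qquad\square$$

At each time define
$$P=\sum_Rw_Ry_R,\qquad Z=\sum_vz_v,$$
$$Y=\sum_vz_v\ell_v=\sum_Ry_Rz(R),\qquad E=\sum_Ry_Rs_R^2\,(w_R+z(R)).$$
By (1), $\sum_vc_v^0\le OPT$.

**Claim A.2** *We have $\bar Z\ge(1-\epsilon)OPT$ and $\bar Y\ge(1-\epsilon)\bar Z$.*

**Proof:** By Claim A.1, $y_R^T/y_R^0\le N^2$. Using $\ln(1+x)\ge x-x^2$ for $|x|\le\frac12$ and $\eta T=B$, we get
$$\bar s_R\le\frac{2\ln N}B+\eta\le\frac\epsilon2.$$
For $u\ge0$ we have $\frac{1-u}{1+u}\ge\frac{1-u}2$. Applying this to $u=z(R)/w_R$ and averaging gives $\bar z(R)\ge(1-\epsilon)w_R$ for every $R$. Weak duality now gives the first inequality.

A point with $\ell_v<1$ has $\lambda_v\le\tau:=(1+\epsilon/2)^{-K}$. Each step increases $c_v$ by at most $z_v$, so
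$$\sum_vc_v^t\le OPT+T\bar Z\le(T+2)\bar Z.$$
Hence $Z^t\le Y^t+\tau(T+2)\bar Z$. Finally, $\tau(T+2)\le\epsilon$ because $T\le K^3$. □

**Claim A.3** *We have $\bar P\ge(1-8\epsilon)\bar Y$.*

**Proof:** Regard $\lambda$ as a function of the load, and put $\pi(\ell)=(1+\ell)\lambda(\ell)/(K+1)$. Then $\pi'=\lambda$ and $\pi''=K\lambda/(1+\ell)$. Consider the potential
$$\Phi=\sum_Rw_Ry_R-\sum_vc_v\pi(\ell_v).$$

First update $y$, keeping $c$ fixed. The linear term of the change in $\Phi$ is
$$\sum_R\eta y_Rs_R(w_R-z(R))=\eta E.$$
Along the step, $\pi$ and $\pi''$ grow by a factor of at most $(1+\eta)^{K+1}\le2$. By Cauchy–Schwarz, the square of the change in $\ell_v$ is at most $\eta^2\ell_v\sum_{R\ni v}y_Rs_R^2$. So the second-order loss is at most
$$K\eta^2\sum_Ry_Rs_R^2z(R)\le\eta E/2.$$
Next update $c$. This loses at most $2\epsilon^2\sum_vc_v^t\pi(\ell_v^t)\le4\eta\epsilon^2(Z+Y)$. Altogether,
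$$\Phi^{t+1}-\Phi^t\ge\eta E^t/2-4\eta\epsilon^2(Z^t+Y^t).$$

We have $\Phi^0\ge-OPT$. By Claim A.1, $\Phi^T\le P^T\le2\sqrt{\ln N}\cdot OPT$. Claim A.2 gives $OPT\le2\bar Y$ and $\bar Z\le2\bar Y$. Summing over $t$, we obtain
$$\bar E\le\frac{6\sqrt{\ln N}}B\,OPT+8\epsilon^2(\bar Z+\bar Y)\le25\epsilon^2\bar Y.$$
Now $Y-P=-\sum_Ry_Rs_R(w_R+z(R))$. If $\bar P\le\bar Y$, then Cauchy–Schwarz gives
$$\bar Y-\bar P\le\sqrt{\bar E(\bar P+\bar Y)}\le8\epsilon\bar Y.$$
If $\bar P>\bar Y$, there is nothing to prove. □

Claims A.2 and A.3 give $\bar P\ge(1-10\epsilon)OPT$, which completes the proof of Lemma 3.2.

# B Appendix for Section 4

This appendix proves Proposition 4.3.

## B.1 A Sparse Set of Lines

For a set $S$ of lines, call a point *shared* if it lies on at least two lines of $S$. Let $I(S)$ count the pairs $(L,a)$ in which $L\in S$ and $a$ is a shared point of $L$.

**Lemma B.1** *There is a set $G$ of lines such that:*

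1. *every point lies on at most $d+d^{2/3}$ lines of $G$;*
2. *$|G|\ge(1-o(1))\,d\,|C|$;*
3. *$I(S)\le4|S|$ for every $S\subseteq G$ with $|S|\le2^{d/3}$.*

**Proof:** Choose each line independently with probability $d/n$. A *short cycle* is a cyclic alternating sequence of $j$ distinct lines and $j$ distinct points, with consecutive elements incident and $2\le j\le d$. Delete every chosen line that lies on a short cycle of chosen lines, or that contains a point on more than $d+d^{2/3}$ chosen lines.

Condition on a line $L$ being chosen. The second cause of deletion has probability at most $me^{-\Omega(d^{1/3})}=o(1)$.

For the first cause, note that each step of a cycle changes exactly one coordinate. Every coordinate that is used is therefore used at least twice. So a cycle through $L$ with $j$ lines uses at most $j/2$ coordinates, one of which is that of $L$. There are at most $n^{j/2-1}j^jm^j$ such cycles, and the expected number of chosen ones is at most
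$$n^{j/2-1}(jm)^j(d/n)^{j-1}\le(jmd/\sqrt n)^j\le d^{-j}.$$
Thus $L$ is deleted with probability $o(1)$, and some outcome $G$ satisfies the first two properties.

For the third, form a graph on $S$ by joining the lines through each shared point in a path. It has at least $I(S)/2$ edges. If it has more than $2|S|$ edges, it has a subgraph of minimum degree 3. It then has a cycle on a vertex set $S'$ with $|S'|\le2\log_2|S|+2\le d$.

A point on $j\geq1$ lines of $S'$ contributes at most $j-1$ edges inside $S'$. If the point-line incidence graph of $S'$ were a forest, these contributions would total at most $|S'|-1$. Since there are at least $|S'|$ edges, $S'$ contains a short cycle, a contradiction. □

Fix $G$. All functions below vanish outside $G$, so we may assume that algorithms query only lines of $G$.

## B.2 Masks

Set $\beta=1/\ln d$ and $\gamma=\beta/(1-\beta)$. Define $\rho$ by $(1-\rho)^m=1-\beta$. Then $\rho\le2\beta/m$, $k\beta=o(1)$ and $\beta^k\ge d^{-1/2}$.

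To *mask* a function $Y:G\to\{0,1\}$, mark every point independently with probability $\rho$, and give every line an independent bit that is 1 with probability $\gamma$. A line is *hit* if it contains a mark. The masked function is
$$Y'(L)=\begin{cases}1-Y(L)&\text{if $L$ is hit},\\Y(L)\cdot\mathrm{bit}(L)&\text{otherwise}.\end{cases}$$
For every $Y$ and $L$,
$$\Pr[Y'(L)=1]=\beta.\tag{2}$$
So a single answer reveals nothing about $Y$. We now show that many answers reveal little.

**Lemma B.2** *Fix $L_0\in G$, and let $Y'$ be a masking of $Y$ conditioned on $Y'(L_0)=1$. Let $\mathcal A$ be an algorithm that queries $Y'$ on at most $Q\le2^{d/3}-1$ lines besides $L_0$. There is an algorithm $\mathcal A'$ that queries $Y$ on at most $Q$ lines besides $L_0$ and has the following properties for every $Y$:*

1. *its output has the same distribution as that of $\mathcal A$;*
2. *its expected number of queries is at most $144/d$ times that of $\mathcal A$.*

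**Proof:** We generate the mask lazily. Let $S$ be the set of answered lines. Initially $S=\{L_0\}$, with answer 1. When $\mathcal A$ queries a new line $L$, we proceed in two steps.

1. One at a time, for each point of $L$ that lies on exactly one answered line $L'$, reveal whether it is marked. We call $L'$ *responsible* for this revelation.
2. Reveal $Y'(L)$ and add $L$ to $S$. Here $L$ is responsible.

An unrevealed point lies on at most one answered line. So, given $Y$ and the history, the hidden data of distinct answered lines (their bits and unrevealed points) are independent. Each has its prior distribution, conditioned on that line's answer and revealed points. All other unrevealed data have the prior distribution. Consequently, the law of each revelation depends on $Y$ only through its value on the responsible line.

Call a line *spoiled* if it contains a revealed mark or more than $m/2$ revealed points. If the responsible line is spoiled, $\mathcal A'$ queries $Y$ on it and samples accordingly.

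Otherwise, let $p_0$ and $p_1$ be the probabilities of a positive revelation (a mark, or the answer 1) under the two possible values of $Y$ on that line. The algorithm draws a uniform number in $[0,1]$ and compares it with both. It queries $Y$ only if the comparisons disagree, which happens with probability $|p_0-p_1|$. It never repeats a query. This simulation is exact, and it queries only lines of $S$.

Consider an unspoiled line with $s\le m/2$ revealed points, and put $\beta_s=1-(1-\rho)^{m-s}$. Then $\beta/2\le\beta_s\le\beta$ and $\beta-\beta_s\le s\rho$. Conditioned on its revealed points, its answer is 1 with probability $\beta_s$ or $(1-\beta_s)\gamma$, according to its value under $Y$. Both numbers lie in $[\beta/2,2\beta]$. This has two consequences.

- In step 1, Bayes' rule gives $p_0,p_1\le\rho/(\beta/2)\le4/m$.
- In step 2, $|p_0-p_1|=(\beta-\beta_s)(1+\gamma)\le4s/m$.

Let $I$ be the final value of $I(S)$. Charge a revelation in step 1 to the pair consisting of $L'$ and the point. Charge step 2 to the $s$ pairs consisting of $L$ and one of its revealed points. No pair is charged twice, so the expected number of queries to unspoiled lines is at most $4\,\mathbb EI/m$.

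It remains to count spoiled lines. At most $2I/m$ lines ever have more than $m/2$ revealed points. To count revealed marks, we distinguish three cases for the responsible line.

- If it is unspoiled, a mark appears with probability at most $4/m$.
- If it already has a revealed mark, its answer says nothing about its other points. A mark then appears with probability $\rho\le4/m$.
- Otherwise it has more than $m/2$ revealed points and no revealed mark. Each line produces at most one mark in this state.

Hence the expected number of revealed marks is at most $6\,\mathbb EI/m$, and each spoils at most $2d$ lines. In total, $\mathcal A'$ makes at most $(6+12d)\,\mathbb EI/m\le18\,\mathbb EI/d$ queries in expectation.

If $\mathcal A$ makes $j\ge1$ queries, then $I\le4(j+1)\le8j$ by Lemma B.1. If it makes none, then $I=0$. The lemma follows. □

## B.3 Proof of Proposition 4.3

Let $X_0$ consist of independent fair bits on $G$. For $j=1,\dots,k$, obtain $X_j$ from $X_{j-1}$ by a fresh masking, and set $X=X_k$. Call a line *clean* if it is hit in no round.

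**A good packing exists.** Call $L\in G$ *lucky* if $X_0(L)=1$ and all its $k$ bits are 1. Lines are lucky independently of each other and of the marks, with probability $\theta=\gamma^k/2\ge d^{-1/2}/2$. A clean lucky line has $X(L)=1$.

Let $\Lambda=(1+d^{-1/10})d\theta$. Put $f(L)=1/\Lambda$ on each clean lucky line all of whose points lie on at most $\Lambda$ lucky lines. This is a line packing. By the Chernoff bound, a lucky line fails to qualify with probability at most $k\beta+me^{-\Omega(d^{3/10})}=o(1)$. Therefore
$$\mathbb E\,\mathrm{val}_X(f)\ge(1-o(1))\frac{|G|\,\theta}{|C|\,\Lambda}=1-o(1).$$

**No algorithm finds one.** Let $f_X$ be as in the proposition. Each mark lies on lines of total $f_X$-weight at most 1. So for each round $j$,
$$\mathbb E\sum_{L\text{ hit in round }j}f_X(L)\le\rho m^n\le2\beta|C|.\tag{3}$$
Lines that are not clean thus contribute at most $2k\beta=o(1)$ to $\mathbb E\,\mathrm{val}_X(f_X)$.

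Fix $L_0\in G$. For $y\in\{0,1\}$, let $\mathcal E_y$ be the event
$$X_0(L_0)=y,\qquad X_1(L_0)=\dots=X_k(L_0)=1.$$
The event $\mathcal E_1$ says exactly that $L_0$ is clean and $X(L_0)=1$. The event $\mathcal E_0$ implies that $L_0$ is hit in round 1. By (2), the two events have the same probability.

Also by (2), conditioning on $X_j(L_0)=1$ does not change the law of the earlier rounds. So given $\mathcal E_y$, the function $X_0$ is uniform subject to $X_0(L_0)=y$, and each $X_j$ arises from $X_{j-1}$ by the conditioned masking of Lemma B.2.

Apply that lemma $k$ times to the algorithm on input $L_0$. We obtain an algorithm that queries only $X_0$ and accepts with the same probability. Its expected number of queries is at most
$$\Delta=(144/d)^kd^{k/2}=o(1/d).$$
Unless it makes a query, its behavior does not depend on $y$. Hence
$$\mathbb E[f_X(L_0)\mathbf 1_{\mathcal E_1}]\le\mathbb E[f_X(L_0)\mathbf 1_{\mathcal E_0}]+\Delta.$$
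Sum this over $L_0\in G$, using (3) for round 1 and $|G|\le2d|C|$. The clean lines contribute at most $2\beta+2d\Delta=o(1)$ to $\mathbb E\,\mathrm{val}_X(f_X)$, which completes the proof. □
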